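# Good bounds for polynomial progressions of arbitrary complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x+P_1(y),\dots,x+P_k(y)$ be a polynomial progression. Its *linearization* is the system of linear forms obtained by treating the monomials in $y$ as independent variables. We show that the two configurations have the same multilinear averages, up to a power-saving error, provided they satisfy the same algebraic relations over the dual numbers. This holds in prime fields and, more generally, in finite commutative rings with few non-units, and for that class of rings the hypothesis is also necessary. There is no restriction on the complexity of the progression. In $\mathbb F_p$ the error is $O(p^{-c})$, where the previous general estimate, due to Altman and Sawhney, was $O(\exp(-c(\log\log p)^c))$.

For every polynomial progression, we also prove polynomial control by a Gowers norm whose degree depends only on the degrees of its relations over the rings $\mathbb Q[t]/(t^N)$. The main tool is an inverse theorem with polynomial bounds, valid for all Gowers norms and all finite abelian groups, in which nilsequences are replaced by abstract higher order characters.

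## 1. Introduction

Let $R$ be a finite commutative ring with identity; the main case is $R=\mathbb F_p$. Let $P_1,\dots,P_k\in\mathbb Z[y_1,\dots,y_n]$ be distinct polynomials with zero constant term, where $k\ge2$. Copies of the corresponding progression are counted by
$$\Lambda_P(f_1,\dots,f_k)=\mathbb E_{x\in R,\,y\in R^n}\prod_{i=1}^k f_i(x+P_i(y)).$$
Write $P_i=\ell_i(w_1,\dots,w_m)$, where the $w_l$ are linearly independent integer polynomials with zero constant term and the $\ell_i$ are integer linear forms. The *linearization* of $P$ is the system $\Phi$ of forms $\phi_i(x,z)=x+\ell_i(z)$, with average
$$\Lambda_\Phi(f_1,\dots,f_k)=\mathbb E_{x\in R,\,z\in R^m}\prod_{i=1}^k f_i(\phi_i(x,z)).$$
For instance, $(x,\,x+y,\,x+y^2,\,x+y+y^2)$ linearizes to $(x,\,x+z_1,\,x+z_2,\,x+z_1+z_2)$.

Good bounds are known on the linear side. Following Gowers and Wolf [GW], the *true complexity* $s(\Phi)$ is the least $s$ for which the powers $\phi_i^{s+1}$ are linearly independent. Manners proved, first for six forms in three variables [M1] and then in general [M2], that
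$$|\Lambda_\Phi(f_1,\dots,f_k)|\le\|f_i\|_{U^{s(\Phi)+1}}^{c(\Phi)}\tag{1}$$
for every $i$ and all 1-bounded functions on any finite field of sufficiently large characteristic. Here $c(\Phi)>0$.

Much less is known for polynomial progressions. When the $\phi_i$ are linearly independent, Peluse [P] showed that $\Lambda_P=\Lambda_\Phi+O(p^{-c})$, and Bergelson and Best [BB] extended this to rings. Kuca [K1] obtained a power saving for certain progressions built from an arithmetic progression and independent polynomials. Already for the four-term example above, Kuca's error term [K2] is $o(1)$, and Leng's [L1, L2] is $\exp(-\log^c p)$.

The general result is due to Altman and Sawhney [AS], building on [K3]. Call $P$ *transferable* if every identity $\sum_i q_i(x+P_i(y))=0$ with $q_i\in\mathbb Q[u]$ implies $\sum_i q_i\circ\phi_i=0$. For transferable $P$ with $n=1$, they prove that
$$|\Lambda_P-\Lambda_\Phi|\ll\exp(-c(\log\log p)^c)$$
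for 1-bounded functions on $\mathbb F_p$. Two questions remain.

**Question 1.1.** Can this comparison hold with a power saving, whatever the complexity?

**Question 1.2.** For an arbitrary progression, do its algebraic relations determine a Gowers norm that controls $\Lambda_P$ with polynomial bounds?

Arguments using nilsequences are limited by the inverse theorem for the Gowers norms, whose bounds in $\mathbb F_p$ are quasipolynomial [LSS]. Our argument avoids nilsequences. It works equally well in rings with nilpotent elements, so its hypothesis has to take derivatives into account.

**Definition 1.3.** A *tangent relation* is a tuple of polynomials $q_i\in\mathbb Q[u,u']$ with
$$\sum_i q_i\big(x+P_i(y),\ x'+\nabla P_i(y)\cdot y'\big)=0$$
identically. We call $P$ *tangentially transferable* if every tangent relation also satisfies $\sum_i q_i(\phi_i(v),\phi_i(v'))=0$ identically in $v,v'$.

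This is transferability with $\mathbb Q$ replaced by $\mathbb Q[\varepsilon]/(\varepsilon^2)$. Let $\rho(R)$ be the proportion of non-units in $R$, so that $\rho(\mathbb F_q)=1/q$ and $\rho(\mathbb Z/p^a\mathbb Z)=1/p$.

**Theorem 1.4.** *The following are equivalent.*

(i) *$P$ is tangentially transferable.*

(ii) *There is an integer $C=C(P)$ such that, for every finite commutative ring $R$ in which $C!$ is invertible and all 1-bounded $f_1,\dots,f_k\colon R\to\mathbb C$,*
$$|\Lambda_P(f_1,\dots,f_k)-\Lambda_\Phi(f_1,\dots,f_k)|\le C\rho(R)^{1/C}.$$

Proposition 2.1 verifies (i) in Peluse's case and for the four-term example. It also verifies (i) for *any* distinct forms $\ell_i$, once the degrees of the $w_l$ satisfy no short additive relation.

**Corollary 1.5.** (i) *Let $P$ be tangentially transferable. In fields $\mathbb F_q$ of sufficiently large characteristic, for 1-bounded functions and every $i$,*
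$$|\Lambda_P(f_1,\dots,f_k)|\le\|f_i\|_{U^{s(\Phi)+1}}^{c}+O_P(q^{-c}),\qquad c=c(P)>0.$$

(ii) *For each $m$ there is $c>0$ such that, for large $p$, every subset of $\mathbb F_p$ of size at least $p^{1-c}$ contains $2^m$ distinct points*
$$x+\omega_1y+\omega_2y^2+\omega_3y^4+\dots+\omega_my^{2^{m-1}},\qquad\omega\in\{0,1\}^m.$$

For Question 1.2, let $A$ range over the algebras $\mathbb Q[t]/(t^N)$. Consider polynomial functions $q_i\colon A\to\mathbb Q$ such that $\sum_iq_i(a+P_i(b))=0$ for all $a\in A$ and $b\in A^n$. The *jet complexity* $s_J=s_J(P)$ is the largest degree of any $q_i$ in such a relation.

**Theorem 1.6.** *For every $P$, the number $s_J$ is finite. Put $s=s_J(s_J+1)/2$. There is an integer $C=C(P)$ such that, whenever $C!$ is invertible in $R$, for 1-bounded functions and every $i$,*
$$|\Lambda_P(f_1,\dots,f_k)|\le C\big(\|f_i\|_{U^{s+1}}^{1/C}+\rho(R)^{1/C}\big).$$
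*This statement is false if $s$ is replaced by any number less than $s_J$.*

Both theorems rest on an inverse theorem. Write $\Delta_tf(x)=f(x+t)\overline{f(x)}$.

**Theorem 1.7.** *For each $r\ge1$ there is $C$ with the following property. Let $G$ be a finite abelian group, let $0<\delta\le1/2$, and let $f\colon G\to\mathbb C$ be 1-bounded with $\|f\|_{U^{r+1}}\ge\delta$. Then there is a 1-bounded $\chi$ with $|\langle f,\chi\rangle|\ge\delta^C$ such that*
$$|\langle g,\Delta_t\chi\rangle|\le\delta^{-C}\|g\|_{U^r}^{1/C}$$
*for every $t\in G$ and every 1-bounded $g$.*

Thus *every* derivative of $\chi$ is structured of lower order. Such functions are the higher order characters of Szegedy [S] and of Candela, González-Sánchez and Szegedy [CGS], who prove qualitative inverse theorems for them. Theorem 1.7 does not describe $\chi$ explicitly, unlike the polynomial $U^3$ and $U^4$ inverse theorems over a fixed finite field [GGMT, GP]. We will not need such a description.

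The passage from linear forms to polynomials is guided by the following observation.

**Slogan 1.8.** *Substituting polynomials into a multilinear expression raises its degree, but does not increase its number of arguments.*

We therefore filter functions by this number of arguments, which we call *depth*. Modulo functions of lower depth, characters behave exactly like polynomials over a commutative ring.

**Remark 1.9.** Some transferable progressions are not tangentially transferable (Remark 2.2). For these the power saving fails over rings, and we do not decide whether it holds in $\mathbb F_p$. We also do not close the gap between $s_J$ and $s_J(s_J+1)/2$ when $s_J\ge2$, and we do not compute the constants $C$.

### 1.1. Outline of the paper

Section 2 treats the algebra of tangent relations and proves that (ii) implies (i) in Theorem 1.4. Section 3 sets up a language in which polynomial losses are invisible, and Section 4 proves the inverse theorem. Section 5 introduces depth and completes the proof of Theorem 1.4. Section 6 proves Theorem 1.6.

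### 1.2. Notation

We write $\langle f,g\rangle=\mathbb E f\bar g$ and $f^t(x)=f(x+t)$. The symbol $\mathcal C$ denotes complex conjugation, and $e_p(x)=e^{2\pi ix/p}$. We use the basic properties of Gowers norms [TV, Chapter 11] freely, including monotonicity and the identity $\|f\|_{U^{r+1}}^{2^{r+1}}=\mathbb E_t\|\Delta_tf\|_{U^r}^{2^r}$.

## 2. Preliminaries concerning tangent relations

We begin with examples. Say that $\mathbf b\in\mathbb Z_{\ge0}^m$ *occurs* if the monomial $z^{\mathbf b}$ appears in some polynomial $\sum_ic_i\phi_i^d$ that is independent of $x$.

**Proposition 2.1.** *Let $n=1$ and $a_l=\deg w_l$. If the numbers $\sum_la_lb_l$ are distinct as $\mathbf b$ ranges over the vectors that occur, then $P$ is tangentially transferable. Moreover:*

(i) *every vector that occurs has $\sum_lb_l\le s(\Phi)+1$;*

(ii) *if $P$ is the grid $\{\sum_lg_lw_l:0\le g_l\le M_l\}$, then every vector that occurs has $b_l\le M_l$ for all $l$.*

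*Proof.* Suppose that some tangent relation has $\Psi=\sum_iq_i(\phi_i(v),\phi_i(v'))\ne0$, and choose one with $\Psi$ of least degree. Differentiating in $x$ or $x'$ gives another tangent relation, so $\Psi$ is independent of $x$ and $x'$. Scaling the primed variables, we may also assume that each $q_i$ is homogeneous of the same degree $\mu$ in $u'$.

The part of $\Psi$ of total degree $d$ then has the form $\sum_ic_{i,d}\phi_i(v)^{d-\mu}\phi_i(v')^\mu$. Up to a binomial factor, this is the coefficient of $\varepsilon^\mu$ in $H_d(z+\varepsilon z')$, where $H_d=\sum_ic_{i,d}\phi_i^d$ is independent of $x$. Substitute $z=w(y)$ and $z'=yw'(y)$, which makes $\Psi$ vanish. A monomial $z^{\mathbf b}$ of $H_d$ contributes a polynomial of degree exactly $\sum_la_lb_l$, because the coefficient of $\varepsilon^\mu$ in $\prod_l(1+\varepsilon a_l)^{b_l}$ is positive. These degrees are distinct, so every $H_d$ vanishes. This contradicts $\Psi\ne0$.

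For (i), independence of $x$ gives $\sum_ic_i\phi_i^{e}=0$ for all $e<d$. If $d>s(\Phi)+1$, this forces $c=0$.

For (ii), independence of $x$ says that $\sum_gc_gg^{\mathbf b}=0$ whenever $\sum_l b_l<d$. When $\sum_l b_l=d$, the coefficient of $z^{\mathbf b}$ is a multiple of the same sum. If some $b_l>M_l$, then $g^{\mathbf b}$ agrees on the grid with a polynomial of lower degree, so this coefficient is zero. ∎

For example, the grid $\{x+ay+by^D:0\le a,b\le M\}$ is tangentially transferable whenever $D>M$.

**Remark 2.2.** Take $P_1=2y^3+3y^2$, $P_2=3y^2+6y$, $P_3=-3y^2$, $P_4=P_1+P_2+P_3$ and $P_5=0$, with $w_l=P_l$ for $l\le3$. The polynomials $\sum_i q_i\circ\phi_i$ that are independent of $x$ are spanned by $1$, the $z_l$, and $H=z_1z_2+z_1z_3+z_2z_3$. Since $H(w(y))=3y^4$, the least-degree argument above shows that $P$ is transferable. Since $H(w'(y))=0$, it is not tangentially transferable.

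The next lemma explains why the dual numbers are the only ring that has to be tested.

**Lemma 2.3.** *Let $P$ be tangentially transferable, and let $A=\bigoplus_{d\ge0}A_d$ be a finite-dimensional graded commutative $\mathbb Q$-algebra with $A_0=\mathbb Q$. Suppose that polynomial functions $q_i\colon A\to\mathbb Q$ satisfy $\sum_iq_i(a+P_i(b))=0$ on $A\times A^n$. Then $\Psi=\sum_iq_i\circ\phi_i$ vanishes on $A^{1+m}$.*

*Proof.* For rational $\lambda>0$, let $\delta_\lambda$ multiply $A_d$ by $\lambda^{d^2}$. Write $q_i=\sum_Nq_{i,N}$, where $q_{i,N}\circ\delta_\lambda=\lambda^Nq_{i,N}$, and put $\Psi_N=\sum_iq_{i,N}\circ\phi_i$. Suppose that $\Psi\ne0$, and take $N$ maximal with $\Psi_N\ne0$.

Split $b\in A^n$ as $b_0+b_+$, its parts of zero and positive degree. A sum of two or more positive integers satisfies $(\sum d_j)^2>\sum d_j^2$. Hence Taylor expansion gives
$$\delta_\lambda^{-1}w(\delta_\lambda b)\longrightarrow w(b_0)+\nabla w(b_0)\cdot b_+\qquad(\lambda\to\infty).$$
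Letting $\lambda\to\infty$ in $\lambda^{-N}\Psi(\delta_\lambda a,w(\delta_\lambda b))=0$, we obtain
$$\Psi_N\big(a,\ w(b_0)+\nabla w(b_0)\cdot b_+\big)=0.$$
So for each $\eta\in\bigoplus_{d>0}A_d$, the polynomials $q_{i,N}(u+u'\eta)$ form a tangent relation. Every $a\in A$ lies in $\mathbb Q+\mathbb Q\eta$ for some such $\eta$. The hypothesis therefore gives
$$\sum_iq_{i,N}(\phi_i(v)a)=0\qquad(v\in\mathbb Q^{1+m},\ a\in A).$$

Fix a monomial of degree $d$ in the coordinates of $A$, and let $c_i$ be its coefficient in $q_{i,N}$. The last identity says that $\sum_ic_i\phi_i^d=0$. By polarization, $\sum_ic_i\phi_i(v_1)\cdots\phi_i(v_d)=0$, so this monomial contributes nothing to $\Psi_N$. Hence $\Psi_N=0$, a contradiction. ∎

We will use a standard estimate. If $q$ is a polynomial of degree $d$ on $\mathbb F_p^N$, with $1\le d<p$, then its $d$-th derivative is a nonzero multilinear form, and so
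$$\|e_p(q)\|_{U^d}^{2^d}\le d/p.\tag{2}$$

*Proof that (ii) implies (i) in Theorem 1.4.* Suppose that some tangent relation has $\Psi=\sum_iq_i(\phi_i(v),\phi_i(v'))\neq0$, and clear denominators. Since $\Psi(0)=0$, the polynomial $\Psi$ is not constant. For large $p$, take $R=\mathbb F_p[\varepsilon]/(\varepsilon^2)$ and $f_i(u+\varepsilon u')=e_p(q_i(u,u'))$. Then $\rho(R)=1/p$ and $\Lambda_P=1$, whereas $\Lambda_\Phi=\mathbb E\,e_p(\Psi)\to0$ by (2). ∎

## 3. Formalisms for polynomial bounds

### 3.1. Large and moderate quantities

We work in an ultrapower over $\mathbb N$. Finite sets, groups, rings, functions and families of functions are understood to be internal. The *collections* of functions defined below, and the groups of classes built from them, are external. Degrees of polynomials and numbers of variables are always standard.

Fix a hyperreal $K\ge2$. A number $z$ is *moderate* if $|z|\le K^C$ for some standard $C$. It is *large* if $|z|\ge K^{-C}$ for some standard $C$, and *negligible* otherwise. A function is moderate if its supremum norm is moderate, and all functions below are moderate. A set is *dense* if its density is large. Two functions *correlate* if their inner product is large, and a function correlates with a collection if it correlates with some member.

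If a function has large mean, then it is large on a dense set. By overspill, an internal set of large positive numbers has large infimum, and an internal set of standard integers has a standard upper bound. We use these facts without comment.

### 3.2. Algebras and frames

A *measure* on a finite set $X$ is a complex measure $\nu$ of moderate total variation. Measures may be supported on very sparse sets, such as curves.

**Definition 3.1.** A collection $\mathcal F$ of functions on $X$ *spans* $F$ if every measure $\nu$ with $\nu(F)$ large has $\nu(F')$ large for some $F'\in\mathcal F$. A collection is *closed* if it contains every function that it spans. An *algebra* is a closed collection that contains $1$ and is stable under products and conjugation.

Spanning is transitive. Closed collections are stable under sums, moderate scalar multiples, and averages of moderate families. Pushing measures forward shows that if $\mathcal F$ spans $F$, then $\mathcal F\circ\pi$ spans $F\circ\pi$ for any map $\pi$. Absorbing one factor at a time into the measure shows that if $\mathcal F_i$ spans $F_i$ for $i=1,2$, then $\mathcal F_1\mathcal F_2$ spans $F_1F_2$. In particular, if a collection contains $1$ and is stable under products and conjugation, then its span is an algebra.

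The next definition is modelled on the vector-valued nilcharacters and symbols of Green, Tao and Ziegler [GTZ], and on Szegedy's rank one modules [S].

**Definition 3.2.** Let $\mathcal B$ be an algebra on $X$. A *$\mathcal B$-frame* is a moderate family $(\chi_\theta)_{\theta\in\Theta}$ of functions on $X$, with $\Theta$ finite, such that
$$\mathbb E_\theta|\chi_\theta(x)|^2=1\ \text{ for every }x,\qquad\chi_\theta\overline{\chi_{\theta'}}\in\mathcal B\ \text{ for all }\theta,\theta'.$$
Frames $\chi,\chi'$ are *equivalent* if all the products $\chi_\theta\overline{\chi'_{\theta'}}$ lie in $\mathcal B$.

Inserting a factor $1=\mathbb E_\theta|\chi_\theta|^2$ shows that equivalence is transitive. Under pointwise multiplication, indexed by $\Theta\times\Theta'$, the classes form an abelian group $\operatorname{Pic}(\mathcal B)$. We write it additively; inverses are given by conjugation.

For a class $Q$ represented by $\chi$, put
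$$\mathcal B[Q]=\{F:F\overline{\chi_\theta}\in\mathcal B\text{ for all }\theta\}.$$
This collection is closed. The same insertion shows that it is independent of the representative and is spanned by the functions $b\chi_\theta$ with $b\in\mathcal B$. It contains a function of $L^2$ norm at least $1$, namely some $\chi_\theta$. Also
$$\mathcal B[0]=\mathcal B,\qquad\mathcal B[Q]\,\mathcal B[Q']\subseteq\mathcal B[Q+Q'],\qquad\overline{\mathcal B[Q]}=\mathcal B[-Q].$$
If $\mathcal B\circ\pi\subseteq\mathcal B'$, then composition gives a homomorphism $\pi^*\colon\operatorname{Pic}(\mathcal B)\to\operatorname{Pic}(\mathcal B')$, and $\mathcal B[Q]\circ\pi\subseteq\mathcal B'[\pi^*Q]$. For a translation-invariant algebra on a group, we write $Q^t$ for the translate of $Q$.

**Lemma 3.3.** *Suppose that $\mathcal B$ and $Q$ are translation-invariant. If some $F\in\mathcal B[Q]$ correlates with $\mathcal B$, then $Q=0$.*

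*Proof.* Multiplying by an element of $\mathcal B$, we may assume that $\mathbb EF$ is large. The constant function $\mathbb E_tF^t$ lies in $\mathcal B[Q]$, and hence so does $1$. So every member of a frame for $Q$ lies in $\mathcal B$. ∎

### 3.3. Characters

**Definition 3.4.** Let $G$ be a finite abelian group, and let $\mathcal A_0(G)$ be the span of $1$. For $r\ge1$, let $\mathcal S_r(G)$ be the group of translation-invariant classes in $\operatorname{Pic}(\mathcal A_{r-1}(G))$. A *character of degree $r$* with *symbol* $T\in\mathcal S_r(G)$ is an element of $\mathcal A_{r-1}[T]$. Let $\mathcal A_r(G)$ be the span of all characters of degree $r$.

By induction, the $\mathcal A_r$ form an increasing sequence of algebras, and algebras and symbols pull back under affine homomorphisms. The pullback of a symbol depends only on the linear part of the map. By Lemma 3.3, characters of degree $r$ that correlate have the same symbol.

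If $\chi$ is a character of degree $r$, then $\Delta_t\chi\in\mathcal A_{r-1}$ for all $t$. Conversely, suppose that $\chi$ has this property and that $\|\chi\|_2$ is large. Then $(\chi^t/\|\chi\|_2)_{t\in G}$ is a frame, and $\chi$ is a character whose symbol is the class of this frame.

**Lemma 3.5.** *If $g$ correlates with $\mathcal A_r$, then $\|g\|_{U^{r+1}}$ is large.*

*Proof.* This is clear for $r=0$. Otherwise $g$ correlates with a character $\chi$ of degree $r$. Since $|\langle g,\chi\rangle|^2=\mathbb E_t\langle\Delta_tg,\Delta_t\chi\rangle$, the function $\Delta_tg$ correlates with $\mathcal A_{r-1}$ for a dense set of $t$. Now apply induction. ∎

## 4. The inverse theorem

Let $\mathcal T(f)$ denote the algebra generated by the translates of $f$.

**Proposition 4.1.** *Let $r,a\ge1$ be standard. There is an internal map $f\mapsto\chi_f$, defined on the 1-bounded functions on $G$ with $\|f\|_{U^{r+1}}\ge K^{-a}$, such that $\chi_f$ is a 1-bounded character of degree $r$ that lies in $\mathcal T(f)$ and correlates with $f$. Moreover, $\chi_f$ remains a character if $K$ is increased.*

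Step 1 below is Gowers's argument [G]. Step 2 adapts Tao's treatment of product sets [T]; compare Milićević's abstract Balog–Szemerédi–Gowers argument [Mi]. Kernels like the one we use appear in the spectral approach of [CGS].

*Proof.* For $r=1$, take a Fourier character at which $\hat f$ is large. It is a moderate multiple of a weighted average of translates of $f$, so it lies in $\mathcal T(f)$.

Let $r\ge2$. By induction, there are a dense set $H$, a large $\delta>0$, and a family of 1-bounded characters $\chi_h\in\mathcal T(f)$ of degree $r-1$ such that, after rotating each $\chi_h$,
$$\langle\Delta_hf,\chi_h\rangle\ge\delta\qquad(h\in H).$$
Let $\sigma(h)$ be the symbol of $\chi_h$, and put $\gamma(h)=(h,\sigma(h))$. Define the *defect* of a quadruple $(h,h-u,h',h'-u)\in H^4$ to be
$$\sigma(h)-\sigma(h-u)-\sigma(h')+\sigma(h'-u).$$

**Step 1: every dense $H'\subseteq H$ has many quadruples of defect zero.** Put
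$$M(x,y)=1_{H'}(y-x)\overline{\chi_{y-x}(x)}.$$
Then $\mathbb E_{x,y}\overline{f(x)}M(x,y)f(y)$ is large. By two applications of Cauchy–Schwarz, so is
$$\mathbb E_{u,h,h'}\,1_{h,\,h-u,\,h',\,h'-u\in H'}\ \mathbb E_x\,\overline{\chi_h(x)}\,\chi_{h-u}(x+u)\,\chi_{h'}(x)\,\overline{\chi_{h'-u}(x+u)}.$$
So the inner mean is large on a dense set of triples $(u,h,h')$. By Lemma 3.3, the corresponding quadruples have defect zero.

**Step 2: on some dense set there are only moderately many defects.** By Step 1, there is a dense set of pairs $(b,c)\in H'\times H'$ for which $\gamma(b)-\gamma(c)$ is *popular in $H'$*. By this we mean that it equals $\gamma(b')-\gamma(c')$, with $b',c'\in H'$, for a dense set of $b'$.

We use the paths of length three lemma [TV, Corollary 6.20]. In a bipartite graph of density $\eta\le 1/2$, there are subsets of the two sides, each of density at least $\eta^{O(1)}$, such that every vertex of the first is joined to every vertex of the second by at least an $\eta^{O(1)}$ proportion of the possible paths of length three. Concatenating two such paths, we find a dense $H''\subseteq H'$ in which any two elements are joined by a dense set of walks of length six with popular steps. Thus, for all $b,c\in H''$:

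(a) $\gamma(b)-\gamma(c)$ is a sum of six elements that are popular in $H'$;

(b) $\gamma(b)-\gamma(c)=\sum_{l=1}^6(\gamma(x_l)-\gamma(y_l))$ for a dense set of the solutions in $G^{12}$ of $\sum_l(x_l-y_l)=b-c$.

Apply this with $H'=H$ to obtain $H_1$, and then with $H'=H_1$ to obtain $H_2$. Let $\tau$ be the defect of any quadruple in $H_2$. By (a),
$$(0,\tau)=\sum_{l=1}^{12}\big(\gamma(b_l)-\gamma(c_l)\big)=\sum_{l\in\mathbb Z/12\mathbb Z}\big(\gamma(b_l)-\gamma(c_{l+1})\big).$$
Here $b_l,c_l\in H_1$, the differences $b_l-c_l$ are fixed, and $(b_l)$ ranges over a dense subset of $G^{12}$. Hence $(b_l-c_{l+1})_l$ ranges over a dense set of the 12-tuples with sum zero. Applying (b) for $H_1$ to each term, we get
$$\tau=\sum_{l=1}^{72}(\sigma(x_l)-\sigma(y_l))$$
on a dense set $\Omega$ of the solutions in $G^{144}$ of $\sum_l(x_l-y_l)=0$.

The set $\Omega$ depends internally on the quadruple. A maximal family of quadruples with disjoint sets $\Omega$ has moderate size, and quadruples whose sets meet have equal defects. So the quadruples in $H_2$ can be partitioned into moderately many classes, on each of which the defect is constant.

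**Step 3: a weak character.** Define $M$ using $H'=H_2$, and put $F(x)=\mathbb E_yM(x,y)f(y)$. Then $F$ lies in $\mathcal T(f)$ and correlates with $f$. We claim that, for every $t$,
$$\text{if }\mathbb E\,g\,\Delta_tF\text{ is large, then }\|g\|_{U^r}\text{ is large.}\tag{3}$$
Expand both copies of $F$ and remove $f$ by Cauchy–Schwarz. This shows that
$$\mathbb E_{x,u}\,\overline{\Delta_ug(x)}\,\kappa_u(x+t)\,\overline{\kappa_u(x)}$$
is large, where
$$\kappa_u(x)=\mathbb E_yM(x,y)\overline{M(x+u,y)}=\mathbb E_h1_{h,\,h-u\in H_2}\overline{\chi_h(x)}\chi_{h-u}(x+u).$$
Expanding both copies of $\kappa_u$, we find that for a dense set of $u$, the function $\Delta_ug$ correlates with a character $\psi_u$ of degree $r-1$ whose symbol is the defect of a quadruple in $H_2$. By Step 2, we may pass to a dense set $Y$ of $u$ on which this symbol is constant.

After rotating the $\psi_u$, the average $\mathbb E_x\overline{g(x)}\,\mathbb E_{u\in Y}g(x+u)\overline{\psi_u(x)}$ is large. By Cauchy–Schwarz, $g^u\overline{g^{u'}}$ correlates with $\psi_u\overline{\psi_{u'}}$ for a dense set of pairs $u,u'\in Y$. The latter function lies in $\mathcal A_{r-2}$. By Lemma 3.5, $\|\Delta_{u-u'}g\|_{U^{r-1}}$ is large for these pairs, and (3) follows.

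**Step 4: a character.** The average $\mathbb E_t\|\Delta_tF\|_2^2=\|F\|_2^4$ is large. Taking $g=\overline{\Delta_tF}$ in (3), we see that $\|F\|_{U^{r+1}}$ is large. So $F$ correlates with its dual function
$$D(x)=\mathbb E_{h\in G^{r+1}}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}F(x+\omega\cdot h),$$
where $\omega\in\{0,1\}^{r+1}$. This function lies in $\mathcal T(f)$, and
$$\Delta_tD(x)=\mathbb E_{h',h}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}(\Delta_{t+\omega\cdot h'}F)(x+\omega\cdot h).$$

Suppose that $\nu(\Delta_tD)$ is large, and fix $h'$ so that the expression stays large. For each $x$ and each $\omega\ne0$, the point $x+\omega\cdot h$ is uniformly distributed. So the expression is the inner product of the factor indexed by $\omega$ with a moderate function. By (3), that function has large $U^r$ norm, so by induction it correlates with a character of degree $r-1$. We may therefore replace the factor by such a character.

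Do this for each $\omega$ in turn, and then fix $h$. We conclude that $\nu$ is large on a character of degree $r-1$. Thus $\Delta_tD\in\mathcal A_{r-1}$ for all $t$, and $D$ is a character of degree $r$.

Finally, $\langle f,F\rangle\langle F,D\rangle=\mathbb E_t\mathbb E\,f\,\overline{D^t}\,\Delta_tF$ is large. By (3), some $f\overline{D^t}$ has large $U^r$ norm. By induction, it correlates with a 1-bounded character $\beta\in\mathcal T(f)$ of degree $r-1$. Take $\chi_f=\beta D^t$.

Each choice in this construction can be made internally in $f$, with thresholds that are uniform in $f$ by overspill. Large quantities stay large, and moderate ones stay moderate, when $K$ increases. By induction, the $\chi_h$ and $\beta$ remain characters at the larger scale, and the same verification then applies to $D$. ∎

*Proof of Theorem 1.7.* Suppose that for each positive integer $C$ there is a counterexample $(G,\delta,f)$. Form their ultraproduct, so that $C$ is unbounded, and put $K=1/\delta$. The function $\chi_f$ satisfies the required correlation bound. So there are $t$ and a 1-bounded $g$ with
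$$\eta:=|\langle g,\Delta_t\chi_f\rangle|>K^C\|g\|_{U^r}^{1/C}.$$
At the scale $K'=K/\eta\ge K$, the number $\eta$ is large, while $\|g\|_{U^r}\le K'^{-C}$ is negligible. This contradicts Lemma 3.5, since $\Delta_t\chi_f\in\mathcal A_{r-1}$ at that scale. ∎

We will insert characters into averages by Manners's "stashing" device [M2], which is used for the same purpose in [AS].

**Lemma 4.2.** *Let $\Lambda(f)=\mathbb E fg$. Suppose that $\Lambda$ is large at some function, and that every function at which it is large has some large Gowers norm. Then $\Lambda$ is large at a character of degree $r$, for every sufficiently large standard $r$.*

*Proof.* By Cauchy–Schwarz, $\Lambda(\bar g)=\|g\|_2^2$ is large. So $\bar g$ has a large Gowers norm, and Proposition 4.1 applies to a rescaling of $\bar g$. ∎

## 5. The detailed strategy for Theorem 1.4

From now on, $R$ is a finite commutative ring in which every standard positive integer is invertible and for which $\rho(R)$ is negligible. A *space* is a module $R^N$ with $N$ standard. Polynomial maps between spaces may have arbitrary coefficients in $R$.

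### 5.1. Symbols are homogeneous polynomials

**Lemma 5.1.** *For every space $V$, the group $\mathcal S_r(V)$ is a $\mathbb Q$-vector space. To each $T\in\mathcal S_r(V)$ there corresponds a symmetric multi-additive expression $T(\alpha_1,\dots,\alpha_r)\in\mathcal S_r(U)$ in linear maps $\alpha_l\colon U\to V$. It commutes with linear pullback and satisfies $\alpha^*T=T(\alpha,\dots,\alpha)$.*

*Proof.* Choose $\chi\in\mathcal A_{r-1}[T]$ with $\|\chi\|_2\ge1$. By Lemma 3.5, $\|\chi\|_{U^{r+1}}$ is large. By Lemma 3.3, it follows that $\sum_\omega(-1)^{|\omega|}(x+\omega\cdot h)^*T=0$ on $V^{r+2}$. Pulling back, we see that all $(r+1)$-fold differences of the map $\alpha\mapsto\alpha^*T$ vanish. Its $r$-fold difference
$$B_T(\alpha_1,\dots,\alpha_r)=\sum_{\omega\in\{0,1\}^r}(-1)^{r-|\omega|}(\omega\cdot\alpha)^*T$$
is therefore symmetric and multi-additive.

We claim that $B_T=0$ implies $T=0$. Evaluate $B_T$ at the coordinate projections $V^r\to V$. If the result is zero, then $\chi(h_1+\dots+h_r)$ is spanned by products $\beta b$, where $\beta\in\mathcal A_{r-1}(V^r)$ and $b$ is a product of functions that each omit some $h_l$. Hence, for some such $b$, the function
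$$g(h)=\chi(h_1+\dots+h_r)\overline{b(h)}$$
has large $U^r(V^r)$ norm. In the average defining this norm, shift the $l$-th direction by a new variable $h_l$ in the $l$-th copy of $V$, and then fix the old variables. Every factor now omits some $h_l$, apart from one translate of $\chi(h_1+\dots+h_r)$ or its conjugate. By $r$ applications of Cauchy–Schwarz, $\|\chi\|_{U^r}$ is large. So $\chi$ correlates with $\mathcal A_{r-1}$, by Proposition 4.1 if $r\ge2$ and directly if $r=1$. Lemma 3.3 gives $T=0$, as claimed.

Let $N$ be a standard positive integer. If $NT=0$, then
$$B_T(\alpha_1,\alpha_2,\dots)=NB_T(\alpha_1/N,\alpha_2,\dots)=0,$$
so $T=0$. Comparing $r$-fold differences gives $N^r(\mathrm{id}/N)^*T=T$ and $B_T(\mathrm{id},\dots,\mathrm{id})=r!\,T$. So $\mathcal S_r(V)$ is uniquely divisible, and $B_T/r!$ is the required expression. ∎

### 5.2. Depth

For a space $U$, let $\mathcal D_j(U)$ be the span of all functions $F\circ\pi$, where $\pi\colon U\to V$ is a polynomial map to some space and $F\in\mathcal A_j(V)$. These are the functions of *depth at most $j$*. Concatenating maps shows that $\mathcal D_j(U)$ is an algebra. These algebras increase with $j$ and are preserved by polynomial pullback, and $\mathcal D_0=\mathcal A_0$.

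For $j\ge1$, let $\mathcal P_j(U)\subseteq\operatorname{Pic}(\mathcal D_{j-1}(U))$ be the subgroup consisting of all classes $\pi^*T$ with $T\in\mathcal S_j(V)$. Then $\mathcal D_j(U)$ is spanned by the collections $\mathcal D_{j-1}[Q]$ with $Q\in\mathcal P_j(U)$.

Pulling back from $V^j$ extends the expression in Lemma 5.1 to polynomial maps $\pi_l\colon U\to V$. The result $T(\pi_1,\dots,\pi_j)\in\mathcal P_j(U)$ is still multi-additive. It vanishes if some $\pi_l$ is constant, because symbols are translation-invariant.

**Lemma 5.2.** *The group $\mathcal P_j(U)$ is a $\mathbb Q$-vector space. It is the direct sum of homogeneous parts of degrees $d\ge j$, on which pullback by the dilation $u\mapsto\lambda u$, for $\lambda\in\mathbb Q$, acts as $\lambda^d$.*

*If $Q$ is homogeneous of degree $d$, there is a symmetric multi-additive expression $Q(\pi_1,\dots,\pi_d)$ in polynomial maps to $U$. It commutes with polynomial pullback and satisfies $\pi^*Q=Q(\pi,\dots,\pi)$.*

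*Proof.* Let $v\colon U\to V$ list the nonconstant monomials of degree at most $N$. Every polynomial map is an affine function of $v$ once $N$ is large enough. So $\mathcal P_j(U)$ is the increasing union of the groups $v^*\mathcal S_j(V)$.

We have $v(\lambda u)=E_\lambda v(u)$ for a diagonal map $E_\lambda$. By Lemma 5.1, $\mathcal S_j(V)$ splits into subspaces on which $E_\lambda^*$ acts as $\lambda^d$, for $j\le d\le jN$. The kernel of $v^*$ is a subgroup preserved by every $E_\lambda^*$.

By a Vandermonde determinant, the ring generated by these operators contains a nonzero integer multiple of the projection onto each subspace. It therefore contains every rational multiple, because the numbers $\lambda^d$ generate $\mathbb Q$ additively. So the kernel is a graded $\mathbb Q$-subspace. This proves the first paragraph of the lemma.

Let $v_a$ be the symmetric $R$-multilinear polarization of the degree $a$ part of $v$. If $Q$ is the degree $d$ part of $v^*T$, define $Q(\pi_1,\dots,\pi_d)$ to be the symmetrization of
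$$\sum_{a_1+\dots+a_j=d}T\big(v_{a_1}(\pi_1,\dots,\pi_{a_1}),\ \dots,\ v_{a_j}(\pi_{d-a_j+1},\dots,\pi_d)\big).\tag{4}$$
This has the stated properties. ∎

Write $u$ for the identity map of $U$. If $Q=\sum_dQ_d$ is the homogeneous decomposition, then
$$Q^t-Q=\sum_d\sum_{l\ge1}\binom dl Q_d(\underbrace{t,\dots,t}_{l},u,\dots,u).\tag{5}$$
In particular, differencing lowers the degree.

Classes in $\mathcal P_j(U)$ are usually not translation-invariant, but we will show that the conclusion of Lemma 3.3 holds for them. This needs the multiplication in $R$, through a ratio-set argument familiar from sum-product theory [BKT].

**Lemma 5.3.** *Suppose that an external abelian group has $l$ commuting $R$-module structures $\cdot_1,\dots,\cdot_l$. If $L(a)=\sum_{i=1}^la\cdot_iC_i$ vanishes on a dense subset of $R$, then it vanishes identically.*

*Proof.* We use induction on $l$, the case $l=0$ being trivial. Let $H$ be a dense set of units on which $L$ vanishes. By averaging, there is a dense set $Y$ of units $b$ for which $H\cap b^{-1}H$ is dense. For such $b$, the expression
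$$L(ba)-b\cdot_lL(a)=\sum_{i<l}a\cdot_i(b\cdot_iC_i-b\cdot_lC_i)$$
vanishes on a dense set of $a$. By induction, it vanishes for all $a$.

The set $\Sigma$ of those $b$ with $L(ba)=b\cdot_lL(a)$ for all $a$ is an external subring. It is closed under inverting units, and it contains $Y$. Given $c\in R$, Cauchy–Schwarz provides at least $|Y|^4/|R|$ solutions in $Y$ of $b_1c-b_2=b_3c-b_4$. At most $\rho(R)|R|^3$ of these have $b_1-b_3$ a non-unit. So for some solution we have $c=(b_2-b_4)/(b_1-b_3)\in\Sigma$.

Thus $L(a)=a\cdot_lL(1)$ for every $a$. Taking $a\in H$ gives $L(1)=0$. ∎

**Proposition 5.4.** (i) *If $Q\in\mathcal P_j(U)$ and some $F\in\mathcal D_{j-1}[Q]$ has large mean, then $Q=0$.*

(ii) *If $g$ correlates with $\mathcal D_j(U)$, then some Gowers norm of $g$ is large.*

*Proof.* (i) We use induction on the degree of $Q$. For a dense set of $t$, the function $\Delta_tF\in\mathcal D_{j-1}[Q^t-Q]$ has large mean, so $Q^t=Q$. By Lemma 3.3, it suffices to prove that $Q^t=Q$ for every $t$.

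Suppose otherwise. By (5), there is a largest $d$ such that $Q_d(t,h_2,\dots,h_d)\in\mathcal P_j(U^{d-1})$ is nonzero for some $t\in U$. The degree $d-1$ part of (5) is then $d\,Q_d(t,u,\dots,u)$. By polarization, $Q_d(t,h_2,\dots,h_d)=0$ whenever $Q^t=Q$.

Fix a coordinate vector $e$ of $U$. The stabilizer of $Q$ is a subgroup containing a dense set. Taking differences within a line parallel to $e$, we see that it contains $ae$ for a dense set of $a\in R$. So
$$L(a)=Q_d(ae,h_2,\dots,h_d)$$
vanishes on a dense set.

Now expand $L(a)$ using (4). A term in which $ae$ occupies an argument of $T$ by itself is zero. In any other term, the scalar $a$ can be moved onto one of the $h_i$. Thus $L(a)=\sum_{i=2}^da\cdot_iC_i$, where the classes $C_i$ are multi-additive in $h_2,\dots,h_d$, and $a\cdot_i$ denotes pullback by $h_i\mapsto ah_i$. These operations are commuting $R$-module structures on the group of multi-additive classes. By Lemma 5.3, $L=0$. This holds for every $e$, so additivity in $t$ contradicts the choice of $d$.

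(ii) The case $j=0$ is clear. Otherwise $g$ correlates with some $\mathcal D_{j-1}[Q]$, and we use induction on $j$ and then on the degree of $Q$. If $Q=0$, then $j$ can be reduced. If not, then $\Delta_tg$ correlates with $\mathcal D_{j-1}[Q^t-Q]$ for a dense set of $t$. For each such $t$, there is a standard $r$ with $\|\Delta_tg\|_{U^r}\ge K^{-r}$. By overspill and monotonicity, one $r$ works for all of them. So $\|g\|_{U^{r+1}}$ is large. ∎

### 5.3. The linear system

Let $V=R^{1+m}$. For an algebra $\mathcal B$ on $R$, let $\mathcal B^\Phi$ be the algebra on $V$ spanned by the products $\prod_ib_i\circ\phi_i$ with $b_i\in\mathcal B$. For a tuple $\mathbf Q$ of classes $Q_i\in\operatorname{Pic}(\mathcal B)$, put
$$[\mathbf Q]=\sum_i\phi_i^*Q_i\in\operatorname{Pic}(\mathcal B^\Phi).$$
If $[\mathbf Q]=0$ and $f_i\in\mathcal B[Q_i]$, then $\prod_if_i\circ\phi_i\in\mathcal B^\Phi$.

When classes cancel on $V$, the product of the corresponding functions has lower order. We need to know that it is spanned by *products* of lower order functions. We prove this first for degree and then for depth.

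**Lemma 5.5.** *If $T_i\in\mathcal S_d(R)$ and $\sum_i\phi_i^*T_i=0$ in $\mathcal S_d(V)$, then $[\mathbf T]=0$ in $\operatorname{Pic}(\mathcal A_{d-1}^\Phi)$.*

*Proof.* Write $\mathcal M(\mathbf T)$ for the collection $\mathcal A_{d-1}^\Phi[\,[\mathbf T]\,]$. The class $[\mathbf T]$ is translation-invariant, and the hypothesis gives $\mathcal M(\mathbf T)\subseteq\mathcal A_{d-1}(V)$. In particular, some member of $\mathcal M(\mathbf T)$ correlates with $\mathcal A_{d-1}(V)$.

Suppose that $F\in\mathcal M(\mathbf T)$ correlates with a character $\psi$ of degree $e$, where $1\le e<d$. Since $2$ is invertible, averaging over $t_1,\dots,t_{2^e}\in V$ shows that, for some choice of these elements,
$$F(2v)\prod_{l=1}^{2^e}\overline{F(v+t_l)}\quad\text{correlates with}\quad\psi(2v)\prod_{l=1}^{2^e}\overline{\psi(v+t_l)}.$$
By Lemma 5.1, the first function lies in $\mathcal M((2^d-2^e)\mathbf T)$ and the second lies in $\mathcal A_{e-1}(V)$.

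Apply this for $e=d-1,\dots,1$. We find a member of $\mathcal M(N\mathbf T)$ with large mean, where $N=\prod_{e=1}^{d-1}(2^d-2^e)$. By Lemma 3.3, $[N\mathbf T]=0$. Running the argument with $\mathbf T/N$ in place of $\mathbf T$ finishes the proof. ∎

**Lemma 5.6.** *Let $\psi$ be a character on $V$ with symbol $T\in\mathcal S_e(V)$, and suppose that $\psi$ correlates with some product $\prod_if_i\circ\phi_i$. Then $T=\sum_i\phi_i^*T_i$, where each $T_i\in\mathcal S_e(R)$ is an integer combination of pullbacks of $T$ by linear maps $R\to V$.*

*Proof.* Let $z$ run along lines in an integer direction at which the $\ell_i$ take distinct values. The generalized von Neumann inequality then gives $|\Lambda_\Phi(g_1,\dots,g_k)|\le\|g_i\|_{U^{k-1}}$ for 1-bounded functions.

Any product $\prod_i f_i\circ\phi_i$ that correlates with $\psi$ has large $U^{e+1}$ norm. Applying the inequality to its $(e+1)$-fold derivatives shows that each $\|f_i\|_{U^{e+k}}$ is large. By Lemma 4.2, we may replace the $f_i$ by characters, one at a time.

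There is therefore a least $d\ge e$ such that $\psi$ correlates with $\mathcal A_d^\Phi$. Take the $f_i$ to be characters of degree $d$, with symbols $T_i$. If $d>e$, then Lemma 3.3 gives $\sum_i\phi_i^*T_i=0$. By Lemma 5.5 the product lies in $\mathcal A_{d-1}^\Phi$, contradicting minimality. So $d=e$, and $T=\sum_i\phi_i^*T_i$.

By Lemma 5.1, a rational relation $\sum_ic_i\phi_i^e=0$ implies $\sum_ic_i\phi_i^*T'=0$ for every $T'\in\mathcal S_e(R)$. We may thus arrange that $T_i=0$ outside a set $I$ of indices for which the $\phi_i^e$ are linearly independent. For $v\in\mathbb Q^{1+m}$, let $\iota_v\colon R\to V$ be the map $a\mapsto av$. Then
$$\iota_v^*T=\sum_{i\in I}\phi_i(v)^eT_i.$$
By independence, we can solve for the $T_i$ as rational combinations of the $\iota_v^*T$. Denominators can be absorbed into $v$, since $\iota_{v/N}^*T=N^{-e}\iota_v^*T$. ∎

**Proposition 5.7.** *If $Q_i\in\mathcal P_j(R)$ and $\sum_i\phi_i^*Q_i=0$ in $\mathcal P_j(V)$, then $[\mathbf Q]=0$ in $\operatorname{Pic}(\mathcal D_{j-1}^\Phi)$.*

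*Proof.* We use induction on the largest degree of the $Q_i$, the case $\mathbf Q=0$ being trivial. For $t\in V$, the classes $Q_i^{\phi_i(t)}-Q_i$ have lower degree and satisfy the same hypothesis. So $[\mathbf Q]$ is translation-invariant.

Let $\mathcal M=\mathcal D_{j-1}^\Phi[\,[\mathbf Q]\,]$. By hypothesis, $\mathcal M\subseteq\mathcal D_{j-1}(V)$. By Proposition 5.4(ii), there is a least $e\ge0$ for which some $F\in\mathcal M$ has large $U^{e+1}$ norm. If $e=0$, then Lemma 3.3 finishes the proof.

Suppose that $e\ge1$. By Proposition 4.1, $F$ correlates with a character $\psi\in\mathcal T(F)$ of degree $e$. Membership of $\mathcal T(F)$ has two consequences. First, $\psi\in\mathcal D_{j-1}(V)$. Second, $\psi$ is spanned by products $\prod_if_i\circ\phi_i$, and so it correlates with one.

Write the symbol of $\psi$ as $\sum_i\phi_i^*T_i$, as in Lemma 5.6. The normalized translates of $\psi$ form a frame for this symbol. Taking pullbacks, products and conjugates, we obtain frames $(\chi_{i,\theta})$ for the $T_i$ whose members lie in $\mathcal D_{j-1}(R)$. Put $X_{\boldsymbol\theta}=\prod_i\chi_{i,\theta_i}\circ\phi_i$. Then
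$$\langle F,\psi\rangle=\mathbb E_{\boldsymbol\theta}\big\langle F\overline{X_{\boldsymbol\theta}},\ \psi\overline{X_{\boldsymbol\theta}}\big\rangle.$$
Here $F\overline{X_{\boldsymbol\theta}}\in\mathcal M$ and $\psi\overline{X_{\boldsymbol\theta}}\in\mathcal A_{e-1}(V)$. By Lemma 3.5, some member of $\mathcal M$ has large $U^e$ norm. This contradicts the choice of $e$. ∎

### 5.4. Comparing the averages

To start the induction on depth, we need control by some Gowers norm. This comes from Bergelson's PET induction [B], used over finite fields in [P]. We include the proof to cover our rings.

**Lemma 5.8.** *If $\Lambda_P(f_1,\dots,f_k)$ is large, then each $f_i$ has some large Gowers norm.*

*Proof.* We treat $f_1$. Choose an integer vector at which the top homogeneous part of every $P_i-P_{i'}$ is nonzero. Restrict $y$ to a line in this direction on which the average stays large. This reduces us to polynomials in one variable over $R$ whose differences are nonconstant and have unit leading coefficient. Call such a family *admissible*. Shifting $x$, we may assume that one polynomial other than $P_1$ is zero, and that $P_1$ has the maximal degree $D$.

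If $D=1$, the generalized von Neumann inequality applies. Otherwise, Cauchy–Schwarz removes the function attached to the zero polynomial. It shows that
$$\mathbb E_{x,y}\prod_{P_i\ne0}f_i(x+P_i(y+h))\,\overline{f_i(x+P_i(y))}$$
is large for a dense set of $h$. For each linear $P_i$, merge its two factors into one function.

Consider the differences of the remaining polynomials. Each has leading coefficient either a fixed unit or of the form $c+c'h$ with $c'$ a unit. Since $\rho(R)$ is negligible, we can fix $h$ so that all these coefficients are units. The new family is then admissible.

Choose a nonzero $P_*$ of least degree in the old family, with leading term different from that of $P_1$ if possible. Subtract $P_*(y)$ from every member of the new family. The result contains zero, and $P_1(y+h)-P_*(y)$ has maximal degree in it. Indeed, this polynomial has degree $D$ unless all the nonzero $P_i$ share a leading term. In that case it has degree $D-1$, and no member has higher degree.

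Count the distinct leading coefficients in each degree. The count is unchanged in degrees above $\deg P_*$, and it drops by one in degree $\deg P_*$. So the process terminates, by lexicographic induction. The function $f_1$ is unchanged throughout. ∎

The next lemma turns relations between classes into ordinary polynomial identities.

**Lemma 5.9.** *Suppose that $Q_i\in\mathcal P_j(R)$ satisfy $\sum_i(x+P_i(y))^*Q_i=0$ in $\mathcal P_j(R^{1+n})$. Let $\xi\colon\mathcal P_j(R^N)\to\mathbb Q$ be a $\mathbb Q$-linear map that vanishes in every degree except $D$. Then the functions*
$$q_i(a)=\xi(a^*Q_i),\qquad a\in\mathbb Q[t_1,\dots,t_N],$$
*descend to polynomial functions on the quotient $A$ by the monomials of degree greater than $D$. They satisfy $\sum_iq_i(a+P_i(b))=0$ on $A\times A^n$.*

*Proof.* Expand $a^*Q_i=\sum_dQ_{i,d}(a,\dots,a)$ by multi-additivity. This is a polynomial in the coefficients of $a$. A term $Q_{i,d}(a_1,\dots,a_d)$ with monomial arguments is homogeneous of degree $\sum_l\deg a_l$. So monomials of degree greater than $D$ do not affect $q_i$. The relation follows by pulling back the hypothesis along $(a,b)\colon R^N\to R^{1+n}$. ∎

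*Proof that (i) implies (ii) in Theorem 1.4.* Suppose that for each $C\ge4$ there is a counterexample, with
$$\delta=|\Lambda_P-\Lambda_\Phi|>C\rho(R)^{1/C}.$$
Put $K=4/\delta$, so that $\rho(R)\le K^{-C}$. The ultraproduct satisfies the standing assumptions of this section, and $\Lambda_P-\Lambda_\Phi$ is large at some tuple of functions.

Let $W\colon R^{1+n}\to V$ be the map $W(x,y)=(x,w(y))$. Let $\nu$ be the measure on $V$ given by
$$\nu(F)=\mathbb E\,F\circ W-\mathbb E\,F.$$
Then $\nu(\prod_if_i\circ\phi_i)=\Lambda_P-\Lambda_\Phi$. Whenever this is large, one of the two averages is large. Lemma 5.8 applies to both, so each $f_i$ has a large Gowers norm. By Lemma 4.2, we may replace the $f_i$ by characters.

There is therefore a least $j$ such that $\nu$ is large on some member of $\mathcal D_j^\Phi$. Since $\nu(1)=0$, we have $j\ge1$. We may take this member to be $F=\prod_if_i\circ\phi_i$, with $f_i\in\mathcal D_{j-1}[Q_i]$ and $Q_i\in\mathcal P_j(R)$. Put $Q=\sum_i\phi_i^*Q_i\in\mathcal P_j(V)$.

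One of $F$ and $F\circ W$ has large mean. In either case, Proposition 5.4(i) gives $W^*Q=0$. Apply Lemma 5.9 with $R^N=V$, and then Lemma 2.3. Evaluating the conclusion at the coordinate functions $x,z_1,\dots,z_m\in A$ gives $\xi(Q)=0$. As $D$ and $\xi$ were arbitrary, $Q=0$.

By Proposition 5.7, $F\in\mathcal D_{j-1}^\Phi$. This contradicts the choice of $j$. ∎

*Proof of Corollary 1.5.* Part (i) follows from Theorem 1.4 and (1).

For (ii), the progression is tangentially transferable by Proposition 2.1, since binary expansions are unique. For a set $A$ of density $\alpha$, the linearized average is $\|1_A\|_{U^m}^{2^m}\ge\alpha^{2^m}$. So $\Lambda_P(1_A,\dots,1_A)\ge\alpha^{2^m}-Cp^{-1/C}$. The values of $y$ at which two terms coincide contribute only $O_m(1/p)$. ∎

## 6. A proof of Theorem 1.6

We begin with the lower bound. Take a relation over $\mathbb Q[t]/(t^N)$ in which $q_i$ has degree $d\ge1$, and clear denominators. On $R=\mathbb F_p[t]/(t^N)$, the functions $f_l=e_p(q_l)$ have $\Lambda_P=1$. By (2), $\|f_i\|_{U^d}\to0$ as $p\to\infty$, and also $\rho(R)=1/p$. This proves the last assertion of the theorem.

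It also shows that $s_J$ is finite. Otherwise, an ultraproduct of such examples, with $d\to\infty$, with $p$ growing quickly enough, and with $K=2$, would contradict Lemma 5.8.

For the upper bound, pass to an ultraproduct of counterexamples as in Section 5.4. It suffices to show, under the assumptions of Section 5, that if $\Lambda_P(f_1,\dots,f_k)$ is large, then so is $\|f_1\|_{U^{s+1}}$. Put
$$r_j=\max(s_J-j+1,0),\qquad N_j=r_1+\dots+r_j\le s.$$
By Lemmas 5.8 and 4.2, we may replace $f_2,\dots,f_k$ by characters. So it is enough to prove the following.

**Claim.** *If $\Lambda_P(f_1,\dots,f_k)$ is large and $f_2,\dots,f_k\in\mathcal D_j(R)$, then $\|f_1\|_{U^{N_j+1}}$ is large.*

For $j=0$, we may take $f_2=\dots=f_k=1$, and then $f_1$ has large mean. Let $j\ge1$. We may assume that $f_i\in\mathcal D_{j-1}[Q_i]$, with $Q_i\in\mathcal P_j(R)$, for each $i\ge2$.

We first complete these classes to a relation. By Lemmas 5.8 and 4.2, there is a least $j'\ge j$ such that $\Lambda_P(\,\cdot\,,f_2,\dots,f_k)$ is large on some member of $\mathcal D_{j'}(R)$. Take this member in $\mathcal D_{j'-1}[Q_1]$, with $Q_1\in\mathcal P_{j'}(R)$.

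If $j'>j$, then $f_2,\dots,f_k\in\mathcal D_{j'-1}$, and Proposition 5.4(i) gives $(x+P_1(y))^*Q_1=0$. Setting $y=0$ gives $Q_1=0$, contradicting minimality. So $j'=j$, and the same proposition gives
$$\sum_i(x+P_i(y))^*Q_i=0.$$

Suppose that the homogeneous part $Q_{i,d}$ is nonzero. Apply Lemma 5.9 with $N=1$ and $D=d$, choosing $\xi$ with $\xi(Q_{i,d})\ne0$. This gives a relation over $\mathbb Q[t]/(t^{d+1})$ in which $q_i(\lambda t)=\lambda^d\xi(Q_{i,d})$. Hence $d\le s_J$.

Thus every $Q_i$ has degree at most $s_J$. Differencing lowers the degree, and $\mathcal P_j$ vanishes in degrees below $j$. So all $r_j$-fold derivatives of $f_2,\dots,f_k$ lie in $\mathcal D_{j-1}(R)$. By Cauchy–Schwarz,
$$|\Lambda_P(f_1,\dots,f_k)|^{2^{r_j}}\le\mathbb E_{\mathbf t\in R^{r_j}}|\Lambda_P(\Delta_{\mathbf t}f_1,\dots,\Delta_{\mathbf t}f_k)|.$$
By induction on $j$, the norm $\|\Delta_{\mathbf t}f_1\|_{U^{N_{j-1}+1}}$ is large for a dense set of $\mathbf t$. Hence $\|f_1\|_{U^{N_j+1}}$ is large. This proves the claim and the theorem. ∎
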